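\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{On nilspace systems and their homogeneous models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Host--Kra structure theorem expresses every ergodic $\mb Z$-system of finite order as an inverse limit of nilsystems. For acting groups that are not finitely generated, the natural substitutes for nilsystems are translational systems, which live on compact homogeneous spaces of nilpotent Polish groups. Jamneshan, Shalom and Tao asked whether the theorem holds in this form for $\mb Z^\omega$. We show that it fails, already in order 3 and with no restriction on the nilpotency class. We also determine all countable abelian groups whose ergodic systems of finite order are inverse limits of translational systems: they are the direct sums of a finitely generated group and a group of bounded exponent. In particular, a torsion-free group has this property if and only if it is finitely generated.
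\end{abstract}

\maketitle

\section{Introduction}

\noindent The structure theorems of Host and Kra \cite{HK} and Ziegler \cite{Ziegler} describe the characteristic factors of an ergodic $\mb Z$-system as inverse limits of nilsystems. The Host--Kra factors make sense for any countable abelian group $\Gamma$, and Candela and Szegedy proved that they are always nilspace systems \cite{CS}. Candela, Gonz\'alez-S\'anchez and Szegedy showed that ergodic nilspace systems are inverse limits of nilsystems when $\Gamma$ is finitely generated \cite[Theorem 5.1]{CGS}. This paper concerns the groups that are not finitely generated.

A \emph{$\Gamma$-system} is a standard probability space $(X,\mu)$ with a measure-preserving action of $\Gamma$. Let $\mu^{[n]}$ be the Host--Kra measure on $X^{\{0,1\}^n}$. The system has \emph{order $k$} (meaning at most $k$) if it equals its $k$-th Host--Kra factor. Equivalently, one coordinate is $\mu^{[k+1]}$-almost surely a function of the others; see \cite{HK,BTZ}.

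Nilsystems do not suffice for groups such as $\mb F_p^\omega$ or $\mb Z^\omega=\bigoplus_{\mb N}\mb Z$, because a single quadratic phase can have infinitely many independent derivatives. The usual remedy is to allow larger nilpotent groups.

\begin{defn}\label{def:trans}
A \emph{translational system} is a $\Gamma$-system of the following form. The space is $G/\Lambda$, where $G$ is a nilpotent Polish group and $\Lambda$ is a closed cocompact subgroup. The measure is a $G$-invariant probability measure, and $\Gamma$ acts through a homomorphism $\Gamma\to G$. We say that the system has \emph{degree $k$} if $G$ has class at most $k$. A $\Gamma$-system is an \emph{inverse limit of translational systems} if it is generated by an increasing sequence of factors, each isomorphic to a translational system.
\end{defn}

\noindent We do not ask $G$ to be locally compact, nor $\Lambda$ to be discrete or compatible with a filtration. Our negative results therefore apply to the more restrictive definitions as well.

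Jamneshan, Shalom and Tao proved that, for every $\Gamma$, each ergodic system of order 2 is an inverse limit of translational systems of degree 2 \cite{JST2}. They then asked whether there is an ergodic $\mb Z^\omega$-system of order $k$ that is not an inverse limit of translational systems of degree $k$ \cite[Question 1.5]{JST1}. Every countable abelian group is a quotient of $\mb Z^\omega$, so this asks whether the Host--Kra theorem has a general form in terms of homogeneous spaces.

Several results have come close to such a form. Compact nilspaces are double-coset spaces \cite{CGSfree}. For groups of bounded exponent, ergodic systems of order $k$ are factors of translational systems of degree $k$ \cite{JST3}. Minimal $\mb Z^\omega$-systems of order $k$ are factors of inverse limits of polynomial orbit systems \cite{CGS25}, and the latter embed in translational systems \cite{AJS}. In the finitary setting, the Jamneshan--Tao conjecture was recently proved by embedding nilspaces in nilmanifolds \cite{CGS26}. Our main result shows that in the ergodic setting one cannot in general replace factors, embeddings and double cosets by isomorphisms with homogeneous spaces. It also identifies the groups for which one can.

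\begin{theorem}\label{thm:main}
For a countable abelian group $\Gamma$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every ergodic $\Gamma$-system of finite order is an inverse limit of translational systems.
\item Every ergodic $\Gamma$-system of order $3$ is an inverse limit of translational systems.
\item $\Gamma\cong\mb Z^d\oplus B$, where $d\ge0$ and $B$ has bounded exponent.
\end{enumerate}
\end{theorem}

\noindent This answers the question above for every $k\geq 3$. The structure theorem fails not only for $\mb Z^\omega$ but also for $\mb Q$, for $\mb Z[1/2]$, and for every torsion group of unbounded exponent. By \cite{JST2}, order 3 is the first in which it can fail. Combining Theorem \ref{thm:main} with \cite[Theorem 5.1]{CGS} and \cite[Theorem 5.11]{CS}, we see that for torsion-free groups the hypothesis of finite generation in \cite{CGS} is necessary.

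\begin{corollary}
Let $\Gamma$ be a countable torsion-free abelian group and let $k\ge3$. Every ergodic $\Gamma$-system of order $k$ is an inverse limit of translational systems of degree $k$ if and only if $\Gamma$ is finitely generated.
\end{corollary}

\noindent Theorem \ref{thm:main} splits into the following two statements.

\begin{theorem}\label{thm:neg}
Let $\Gamma$ be an infinite subgroup of $\mb Q/\mb Z$ with $6\Gamma=\Gamma$. Then some ergodic $\Gamma$-system of order $3$ is not an inverse limit of translational systems.
\end{theorem}

\begin{theorem}\label{thm:pos}
Let $B$ be a countable abelian group of bounded exponent. Then every ergodic $(\mb Z^d\oplus B)$-system of finite order is an inverse limit of translational systems.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:neg} and \ref{thm:pos}]
Only (ii)$\Rightarrow$(iii) needs an argument. Suppose that (iii) fails. We first find a homomorphism $\Gamma\to\mb Q/\mb Z$ with infinite image.

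If $\Gamma$ has infinite torsion-free rank, map a free subgroup onto $\mb Q/\mb Z$ and extend by divisibility. Otherwise take $F\cong\mb Z^d$ in $\Gamma$ with $\Gamma/F$ torsion. If $m\Gamma\subset F$ for some $m\geq1$, then $\Gamma$ is the direct sum of its $m$-torsion subgroup and a copy of $m\Gamma$, so (iii) holds. Hence $\Gamma/F$ has unbounded exponent. By Baire's theorem its dual has an element of infinite order, and this is the required homomorphism.

The image either has a Pr\"ufer summand, or has finite 2-primary and 3-primary parts. In both cases $\Gamma$ has a quotient $\Gamma_0$ as in Theorem \ref{thm:neg}. A $\Gamma_0$-system is a $\Gamma$-system with the same factors and the same measures $\mu^{[n]}$. If one of these factors is a translational $\Gamma$-system $G/\Lambda$, then dividing $G$ by the kernel of its action exhibits the factor as a translational $\Gamma_0$-system. So (ii) fails.
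\end{proof}

\noindent The system in Theorem \ref{thm:neg} is explicit, and is given in Section \ref{sec:example}. Its factor $X_2$ of order 2 is a version of Rudolph's example \cite{Rudolph} of an inverse limit of 2-step nilsystems that is not homogeneous. By itself $X_2$ is no counterexample, since it has many homogeneous factors. We add one circle coordinate whose derivatives generate all of $X_2$. In Section \ref{sec:large} we show that this forces every sufficiently large factor to contain $X_2$. In Section \ref{sec:nottrans} we show that no factor containing $X_2$ is translational. These three sections use only standard ergodic theory and harmonic analysis. Theorem \ref{thm:pos} is proved in Section \ref{sec:pos}, using both the factorization theorem and the inverse limit theorem of \cite{CGS}.

Some of the ingredients have precedents. Suspensions were used to make nilsequences periodic by Manners \cite{Manners}. Proving ergodicity by producing too many eigenvalues goes back to Parry \cite{Parry}. Self-joinings near the diagonal are used to study factors of nilsystems in \cite{VJ}. Towers of polynomial cocycles for groups of bounded exponent, as in Proposition \ref{prop:triang}, are familiar from \cite{BTZ,JST1,JST3}.

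\section{A suspension of order three}\label{sec:example}

\noindent We write $\mb T=\mb R/\mb Z$ and $e(t)=e^{2\pi it}$. A function is \emph{unimodular} if it has modulus 1. For an action $(T_a)$ and a unimodular $f$ we put $\Delta_af=(f\circ T_a)\ol f$. Measurable functions are identified when they agree almost everywhere. We begin with two simple facts.

\begin{lemma}\label{lem:leaf}
Let $C$ be a compact metrizable abelian group, let $\iota:\mb R^j\to C$ be an injective continuous homomorphism, and let $C'\le C$ be closed. If a countable union of cosets of $\iota(\mb R^j)$ has positive measure for the Haar measure of $C'$, then $C'$ is finite.
\end{lemma}
\begin{proof}
The $\sigma$-compact subgroup $C''=C'\cap\iota(\mb R^j)$ has positive measure in $C'$. It is therefore open in $C'$, and compact. By the open mapping theorem, $\iota^{-1}(C')$ is isomorphic to $C''$. Since $\mb R^j$ has no nontrivial compact subgroup, $C''$ is trivial and $C'$ is discrete.
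\end{proof}

\begin{lemma}\label{lem:dich}
Let $\mc K$ be a factor of an ergodic system, and let $f$ be a unimodular function such that every $\Delta_af$ is $\mc K$-measurable. Then $\mb E(f|\mc K)$ equals $0$ or $f$.
\end{lemma}
\begin{proof}
The function $\mb E(f|\mc K)\ol f$ is invariant, hence constant. Thus $f$ is an eigenvector of a projection.
\end{proof}

\noindent Until the end of Section \ref{sec:nottrans}, let $\Gamma=A/\mb Z$ be as in Theorem \ref{thm:neg}, where $\mb Z\subset A\subset\mb Q$. Note that $A$ is dense in $\mb R$. Let $A_2\supset A$ be the group generated by the products $aa'$ with $a,a'\in A$.

For $D\le\mb Q$ let $\wh D=\Hom(D,\mb T)$. Given a character $x$ and a rational $q$, we write $qx$ for $s\mapsto x(qs)$, restricted to the appropriate domain. A character is \emph{real} if it has the form $s\mapsto\tau s \bmod 1$ with $\tau\in\mb R$. By Lemma \ref{lem:leaf} the real characters form a null set in $\wh A$. Hence Haar-almost every $\chi\in\wh{\mb Q}$ has the following property:
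\begin{equation}\label{eq:generic}
\text{for every $q\in\mb Q\setminus\{0\}$, the restriction of $q\chi$ to $A$ is not real.}
\end{equation}
Fix such a $\chi$. For $D\in\{A,A_2\}$ put
\[
\mc R_D=\{s\mapsto\chi(qs)+\tau s:\ q\in\mb Q,\ \tau\in\mb R\}\subset\wh D .
\]
This is a countable union of cosets of the group of real characters.

\begin{example}\label{ex:X}
Let $\wt X=\mb R\times\wh{A_2}\times\wh A\times\mb T$. For $a\in A$ define
\[
T_a(r,x,y,z)=\big(r-a,\ \ x+3a\chi,\ \ y+2ax+3a^2\chi,\ \ z+y(a)+x(a^2)+\chi(a^3)\big).
\]
The last three coordinates change as the coefficients of $\chi(t^3)+x(t^2)+y(t)+z$ do under $t\mapsto t+a$. Expanding, we find $T_aT_b=T_{a+b}$. Let $X$ be the quotient of $\wt X$ by the group generated by $T_1$. This is a compact metrizable space with fundamental domain $\{0\le r<1\}$, and Haar measure on $\wt X$ induces a probability measure $\mu$ on it. The group $\Gamma$ acts on $(X,\mu)$. On the fundamental domain, $a$ acts as $T_{a+n}$ with $n=\lfloor r-a\rfloor$.
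\end{example}

\begin{lemma}\label{lem:order}
The system $X$ has order $3$.
\end{lemma}
\begin{proof}
Write points of $\wt X$ as $(r,\eta)$ with $\eta=(x,y,z)$, and note that $T_a$ acts separately on $r$ and on $\eta$. Let $\mc Q$ be the closure of the set of tuples $(T_{a_0+v_1a_1+\dots+v_4a_4}\eta)_{v\in\{0,1\}^4}$, where $\eta$ and the $a_i\in A$ are arbitrary. The coordinates of $T_a\eta$ are polynomials in $a$ of degree at most 3. Hence every tuple in $\mc Q$ has alternating sum zero.

Let $\wt C$ consist of the tuples $(r_v,\eta_v)_v$ such that $v\mapsto r_v$ is affine and $(\eta_v)_v\in\mc Q$. This set is invariant under $(T_{n_v})_v$ for every integer-valued affine map $v\mapsto n_v$. Its image $C$ in $X^{\{0,1\}^4}$ is therefore compact. By construction $\mu^{[4]}$ is a limit of measures carried by $C$, so it is carried by $C$.

Suppose that two elements of $C$ agree outside one vertex, and lift them to $\wt C$. The affine map $r_v-r'_v$ is integer-valued outside that vertex, hence everywhere. We can therefore change one lift so that the two lifts agree outside that vertex. They then agree at the last vertex too.
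\end{proof}

\noindent Let $X_2$ be the factor of $X$ obtained by forgetting $z$. Forgetting $y$ as well gives a factor map $\pi$ onto the compact abelian group
\[
K=(\mb R\times\wh{A_2})/\langle(-1,3\chi)\rangle ,
\]
on which $\Gamma$ acts by translations. The characters of $K$ are the functions $e(tr+x(b))$ with $t\in\mb R$, $b\in A_2$ and $t\equiv3\chi(b)\bmod 1$. Thus $\wh K$ is torsion-free of rank 2. The eigenvalue of such a character is
\begin{equation}\label{eq:eigen}
a\mapsto e\big(3\chi(ab)-ta\big).
\end{equation}
By \eqref{eq:generic} this is trivial only when $b=0$ and $t=0$. Hence $K$ is ergodic.

Let $\mc U$ be the group of unimodular $K$-measurable functions, and let $\mc E\le\mc U$ consist of the unimodular constant multiples of characters of $K$. For $s\in A$, let $\mc V_s$ be the set of unimodular functions on $X$ of the form $e(y(s))h(r,x)$. Each $\mc V_s$ is a coset of $\mc U=\mc V_0$. The union $\mc V$ of these cosets is a group with $\mc V/\mc U\cong A$, and it generates the factor $X_2$. Note that $\Delta_af\in\mc U$ for every $f\in\mc V$.

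\begin{lemma}\label{lem:modules}
Let $f\in L^2(X)$ be nonzero, and suppose that $f\circ T_a=\sigma_af$ with $\sigma_a\in\mc U$ for every $a\in A$. Then $f$ is a constant multiple of an element of $\mc V$. If the $\sigma_a$ are constant, then $f$ is a constant multiple of a character of $K$. In particular $X$ is ergodic.
\end{lemma}
\begin{proof}
Each Fourier component $f_n$ of $f$ in the variable $z$ satisfies the same equation as $f$. Suppose that $f_n\ne0$ for some $n\ne0$. For $v\in\wh\Gamma\subset\wh A$, the map $S_v:y\mapsto y+v$ commutes with $T_1$, so it acts on $X$. We have
\[
\ol{\sigma_a}\cdot(f_n\circ S_v)\circ T_a=e(-nv(a))\,f_n\circ S_v .
\]
There are uncountably many characters $nv$. So the unitary operators $g\mapsto\ol{\sigma_a}\cdot g\circ T_a$ have uncountably many pairwise orthogonal joint eigenvectors, which is impossible. Hence $f$ does not depend on $z$.

Each Fourier component $f_s=e(y(s))h_s(r,x)$ in the variable $y$ again satisfies the same equation. Suppose that the $\sigma_a$ are constant and that $f_s\ne0$ for some $s\ne0$. For $w\in\wh{A_2}$ with $w(2s)=0$, the function $e(y(s))h_s(r,x+w)$ is $T_1$-invariant. It is an eigenfunction with eigenvalue $a\mapsto\sigma_ae(-w(2as))$. Every character of $\Gamma$ has the form $a\mapsto w(2as)$ for such a $w$, so we reach the same contradiction. Thus every eigenfunction is $K$-measurable. This proves the second claim, and ergodicity.

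For general $\sigma_a$, ergodicity shows that each $|f_s|$ is constant and that the quotient of two nonzero components is constant. So only one component is nonzero.
\end{proof}

\section{Large factors contain the second layer}\label{sec:large}

\noindent In this section we prove the following result.

\begin{proposition}\label{prop:large}
Let $(Y_n)$ be an increasing sequence of factors generating $X$. Then $Y_n$ contains $X_2$ for all large $n$.
\end{proposition}

\noindent The proof relies on a description of the symmetries of $X_2$, which is used again in Section \ref{sec:nottrans}.

\begin{defn}
A \emph{lift} of $u\in K$ is an automorphism $g$ of the group $\mc V$ that preserves every $\mc V_s$ and acts on $\mc U$ by $h\mapsto h(\cdot+u)$.
\end{defn}

\noindent Let $g$ be a lift of $u$, and choose a representative $(\rho,w)\in\mb R\times\wh{A_2}$ of $u$. Then there are unimodular functions $\Phi_s$ on $\mb R\times\wh{A_2}$, with $\Phi_{s+s'}=\Phi_s\Phi_{s'}$, such that $g$ acts on $\mc V_s$ by
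\[
e(y(s))\,h(r,x)\ \mapsto\ e(y(s))\,\Phi_s(r,x)\,h(r+\rho,x+w).
\]
We call $g$ \emph{affine} if each $\Phi_s$ is a constant multiple of a character of $\mb R\times\wh{A_2}$. This does not depend on the representative, because $T_1$-invariance gives $h\circ T_1=e(-x(2s)-3\chi(s))\,h$.

The operator $f\mapsto f\circ T_a$, which we also denote by $T_a$, is a lift whose functions are $e(x(2as)+3\chi(a^2s))$. Comparing $T_ag$ with $gT_a$, we find that
\begin{equation}\label{eq:comm}
T_a\,g\,T_a^{-1}g^{-1}\ \text{ multiplies each element of $\mc V_s$ by }\ e(-w(2as))\,\Delta_a\Phi_s .
\end{equation}
Taking $a=1$ gives
\begin{equation}\label{eq:mono}
\Delta_1\Phi_s=e(w(2s)).
\end{equation}

\begin{lemma}\label{lem:affine}
Let $g$ be a lift of the class of $(\rho,w)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If all the commutators in \eqref{eq:comm} are affine, then $g$ is affine.
\item If $g$ is affine, then $2w|_A\in\mc R_A$.
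\item If $g$ commutes with $\Gamma$, then $2w\in\mc R_{A_2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $s$ and choose a real $\kappa\equiv w(2s)\bmod1$. By \eqref{eq:mono}, the function $\Phi'=e(\kappa r)\Phi_s$ belongs to $\mc U$. By hypothesis $\Delta_a\Phi'\in\mc E$ for all $a$. Modulo constants, $a\mapsto\Delta_a\Phi'$ is a homomorphism from the torsion group $\Gamma$ to the torsion-free group $\wh K$, so it is trivial. Thus $\Phi'$ is an eigenfunction, and $\Phi'\in\mc E$.

(ii) Write $\Phi_s=c_s\,e(\tau_sr+x(b_s))$. The maps $s\mapsto\tau_s$ and $s\mapsto b_s$ are additive, so $\tau_s=\tau s$ and $b_s=qs$ for some $\tau\in\mb R$ and $q\in\mb Q$. Hence $\Delta_a\Phi_s=e(3\chi(qas)-\tau as)$. Now apply \eqref{eq:mono}.

(iii) By (i), $g$ is affine. By \eqref{eq:comm} and the last formula, $w(2as)=3\chi(qas)-\tau as$ for all $a,s\in A$. The products $as$ generate $A_2$.
\end{proof}

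\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $F$ be the function on $X$ equal to $e(z)$ on the fundamental domain. On that domain,
\begin{equation}\label{eq:DF}
\Delta_aF=e\big(y(a+m)+x((a+m)^2)+\chi((a+m)^3)\big),\qquad m=\lfloor r-a\rfloor .
\end{equation}
In particular, if $0<a<1$ then $\Delta_aF$ agrees with some $f_a\in\mc V_a$ outside a set of measure $a$.

Let $\lambda$ be the relatively independent self-joining of $X$ over $Y_n$, with ergodic decomposition $\lambda=\int\lambda_\omega\,d\omega$. Almost every $\lambda_\omega$ is a self-joining of $\mu$. We denote points of $X\times X$ by $(\xi,\xi')$. For $f\in L^2(X)$ we have
\begin{equation}\label{eq:join}
\iint f(\xi')\ol{f(\xi)}\,d\lambda_\omega\,d\omega=\|\mb E(f|Y_n)\|_2^2 .
\end{equation}
Hence, for all large $n$, the following set has positive measure:
\[
\Omega=\big\{\omega:\ \|F(\xi')-F(\xi)\|_{L^2(\lambda_\omega)}<1/10\big\}.
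\]

We first show that $Y_n$ contains $K$ for large $n$. For each character $\varphi$ of $K$, the function $\varphi(\xi')\ol{\varphi(\xi)}$ is invariant. So there is $u(\omega)\in K$ with $\pi(\xi')=\pi(\xi)+u(\omega)$, $\lambda_\omega$-almost everywhere. By \eqref{eq:join} and Lemma \ref{lem:dich}, the integral $\int\varphi(u(\omega))\,d\omega$ is 1 if $\varphi$ is $Y_n$-measurable and 0 otherwise. Thus $u(\omega)$ is Haar-distributed on the annihilator $K_n$ of the $Y_n$-measurable characters. The groups $K_n$ decrease to $\{0\}$.

Let $\omega\in\Omega$ and $a\in A\cap(0,1/100)$. In $L^2(\lambda_\omega)$ we have $\|\Delta_aF(\xi')-\Delta_aF(\xi)\|<1/5$, and therefore $\|f_a(\xi')-f_a(\xi)\|<3/5$. So $f_a(\xi')\ol{f_a(\xi)}$ has nonzero integral. Its derivatives are functions of $\pi(\xi)$, so by Lemma \ref{lem:dich} it is itself a function of $\pi(\xi)$. These elements $a$ generate $A$. Consequently, for every $f\in\mc V_s$ there is $gf\in\mc V_s$ with $f(\xi')=(gf)(\xi)$, $\lambda_\omega$-almost everywhere. The map $g$ is a lift of $u(\omega)$, and it commutes with $\Gamma$ because $\lambda_\omega$ is invariant.

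By Lemma \ref{lem:affine}(iii), $u(\omega)$ lies in the image in $K$ of $\{(\rho,w):2w\in\mc R_{A_2}\}$. Doubling has finite kernel on $\wh{A_2}$. So this image is a countable union of cosets of the image of $\mb R^2$, where the second copy of $\mb R$ parametrizes the real characters. The map $\mb R^2\to K$ is injective by \eqref{eq:generic}. Lemma \ref{lem:leaf} now shows that $K_n$ is finite for all large $n$. Hence $K_n$ is trivial for all large $n$, as required.

For such $n$ we have $\pi(\xi')=\pi(\xi)$ almost surely. For $f\in\mc V$ the function $f(\xi')\ol{f(\xi)}$ is then invariant. In coordinates on the fundamental domain, this means that $\lambda_\omega$-almost everywhere
\[
r'=r,\qquad x'=x,\qquad y'=y+v(\omega)
\]
for some $v(\omega)\in\wh A$. As before, \eqref{eq:join} and Lemma \ref{lem:dich} show that $v(\omega)$ is Haar-distributed on the annihilator $V_n$ of $\{s:\mc V_s\subset L^2(Y_n)\}$. The groups $V_n$ decrease to $\{0\}$.

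Let $\omega\in\Omega$, write $v=v(\omega)$, and put $Q=F(\xi')\ol{F(\xi)}$. By \eqref{eq:DF} we have $\Delta_aQ=e(v(a)+mv(1))$, which is a function of $r$. Since $Q$ has nonzero integral, Lemma \ref{lem:dich} shows that $Q$ is a function of $\pi(\xi)$. Choose a real $\kappa\equiv v(1)\bmod1$. The function on $K$ that equals $e(\kappa r)Q$ for $0\le r<1$ is then an eigenfunction, with eigenvalue $a\mapsto e(v(a)-\kappa a)$. By \eqref{eq:eigen} we get $v\in\mc R_A$. Lemma \ref{lem:leaf} shows that $V_n$ is finite for all large $n$, and hence trivial for all large $n$. Thus $Y_n$ contains $X_2$.
\end{proof}

\section{Factors containing the second layer are not translational}\label{sec:nottrans}

\noindent Theorem \ref{thm:neg} follows by combining Lemmas \ref{lem:order} and \ref{lem:modules} and Proposition \ref{prop:large} with the next result.

\begin{proposition}\label{prop:nottrans}
No factor of $X$ containing $X_2$ is isomorphic to a translational system.
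\end{proposition}

\noindent The isomorphism here is only measurable. The following lemma lets us make use of transitivity nevertheless.

\begin{lemma}\label{lem:cont}
Let $G/\Lambda$ be as in Definition \ref{def:trans}. If $\varphi\in L^2(G/\Lambda)$ is an eigenfunction of every element of $G$, then $\varphi$ agrees almost everywhere with a continuous function.
\end{lemma}
\begin{proof}
We use induction on the class $c$ of $G$. If $G$ is abelian, then $G/\Lambda$ is a compact abelian group and $\varphi$ is a multiple of a character.

Let $c\ge2$, and let $G_c$ be the last nontrivial term of the lower central series. This subgroup is central and fixes $\varphi$. The group $\Lambda_1=\ol{G_c\Lambda}$ normalizes $\Lambda$, and the compact group $\Lambda_1/\Lambda$ acts continuously on $G/\Lambda$ on the right. The image of $G_c$ is dense in it, so this action preserves the measure and fixes $\varphi$. Hence $\varphi$ descends to $G/\Lambda_1$, and we apply the inductive hypothesis to $G/\ol{G_c}$.
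\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nottrans}]
Suppose that $Y\cong G/\Lambda$ is such a factor. Then $G$ acts on $L^\infty(Y)$, which contains $\mc V$. We denote the image of $a\in\Gamma$ in $G$ by $T_a$, and the lower central series of $G$ by $G=G_1\ge G_2\ge\cdots$.

We first claim that $G$ preserves $\mc E$ and $\mc V$. Note that an element preserving $\mc E$ preserves the factor $K$, and hence $\mc U$. We prove the claim for $G_j$ by downward induction on $j$. Assume that it holds for $G_{j+1}$. The group $H$ generated by $G_{j+1}$ and the $T_a$ then acts by automorphisms on $\mc E/\{\text{constants}\}=\wh K$ and on $\mc V/\mc U=A$. These automorphisms lie in $\GL_2(\mb Q)\times\GL_1(\mb Q)$, where every element of finite order has order dividing 12.

Let $g\in G_j$. Then $a\mapsto gT_ag^{-1}$ is a homomorphism $\Gamma\to H$. Since $\Gamma$ is torsion and $12\Gamma=\Gamma$, its image acts trivially on $\wh K$ and on $A$. Consider the identity
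\[
(f\circ g)\circ T_a=(f\circ gT_ag^{-1})\circ g .
\]
For $f\in\mc E$ it shows that $f\circ g$ is an eigenfunction of $\Gamma$, so $f\circ g\in\mc E$ by Lemma \ref{lem:modules}. The same holds for $g^{-1}$, so $g$ preserves $\mc E$ and $\mc U$. For $f\in\mc V$ the identity now shows that $\Delta_a(f\circ g)\in\mc U$, so $f\circ g\in\mc V$ by the same lemma. This proves the claim.

Let $G'$ be the kernel of the action of $G$ on $\wh K$ and $A$. It is a normal subgroup of countable index, and it contains every $T_a$. Each $g\in G'$ multiplies the characters of $K$ by constants, so it acts on $L^\infty(K)$ as translation by some $u(g)\in K$. It acts on $\mc V$ as a lift of $u(g)$. The commutators of an element of $G'\cap G_j$ with the $T_a$ lie in $G'\cap G_{j+1}$. By Lemma \ref{lem:affine}(i) and downward induction, all these lifts are affine.

By Lemma \ref{lem:affine}(ii), every representative $(\rho,w)$ of every $u(g)$ satisfies $2w|_A\in\mc R_A$. The map $w\mapsto2w|_A$ is onto $\wh A$, whereas $\mc R_A$ is a null set by Lemma \ref{lem:leaf}. Therefore
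\begin{equation}\label{eq:proper}
u(G')\ne K .
\end{equation}

On the other hand, $G'$ is closed because $G$ acts continuously on $L^2(Y)$. Having countable index, it is open by Baire's theorem. Its orbits in $G/\Lambda$ are thus open and $\Gamma$-invariant. The measure is ergodic and has full support, so $G'$ is transitive.

Applying Lemma \ref{lem:cont} to $G'$, we see that every character of $K$ is represented by a continuous function on $G/\Lambda$. Hence the factor map $G/\Lambda\to K$ has a continuous version $\pi'$. It is surjective, since its image is compact and has full measure. The identity $\pi'(g\xi)=\pi'(\xi)+u(g)$ holds everywhere, by continuity and full support. Transitivity of $G'$ now gives $u(G')=K$, contradicting \eqref{eq:proper}.
\end{proof}

\section{A structure theorem for the remaining groups}\label{sec:pos}

\noindent In this section we prove Theorem \ref{thm:pos}. The terminology of nilspaces follows \cite{Cand1,Cand2}. For a continuous action of a countable abelian group on a compact metric space, the \emph{dynamical $n$-cubes} are the limits of tuples $((\gamma_0+v_1\gamma_1+\dots+v_n\gamma_n)\xi)_{v\in\{0,1\}^n}$. The action has \emph{topological order $k$} if every dynamical $(k+1)$-cube is determined by all but one of its vertices. An \emph{automorphism} is a homeomorphism commuting with the action.

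We use the following known results.
\begin{enumerate}[label=(F\arabic*),leftmargin=1.1cm]
\item An ergodic system of order $k$ is isomorphic to a $k$-step compact nilspace with its Haar measure, on which the group acts by translations \cite[Theorem 5.11]{CS}. This action is distal and the measure has full support, so the action is minimal.
\item Given finitely many translations of a compact nilspace, the nilspace is an inverse limit of finite-rank nilspaces under fibrations consistent with these translations \cite[\S5]{CGS}. Every continuous morphism into a finite-rank nilspace factors through a fibration onto a finite-rank nilspace \cite[\S3]{CGS}.
\item A minimal system of topological order $k$, with its dynamical cubes, is a $k$-step compact nilspace on which the group acts by translations \cite{HKM,GMV3,GGY}.
\item The translation group $\Theta(N)$ of a finite-rank nilspace $N$ is a nilpotent Lie group. Its identity component $\Theta(N)^0$ is transitive on each of the finitely many components of $N$ \cite{CamSzeg}, \cite[\S2.9]{Cand2}.
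\item Every finite $k$-step nilspace is the image, under a fibration, of a product $\prod_{i\le k}\mc D_i(C_i)$ with each $C_i$ a finite abelian group \cite[Theorem 7]{Szeg}; see also \cite[\S3]{CGS25}. Morphisms from $\mc D_1(\mb Z^n)$ lift through fibrations \cite[Corollary A.7]{CGSp}.
\item A minimal system of finite topological order is uniquely ergodic \cite{AJS}.
\end{enumerate}

We shall reduce Theorem \ref{thm:pos} to the product of a nilsystem and a subshift, divided by a finite group. We treat the subshift first.

Let $p$ be a prime. For a minimal system $Z$ of an abelian group, let $\mc P_n$ be the space of continuous functions $Z\to\mb F_p$ of \emph{degree} at most $n$. This means that all $(n+1)$-fold additive differences along the action vanish. We put $\mc P_{-1}=0$. The product rule gives $\mc P_n\mc P_{n'}\subset\mc P_{n+n'}$. If $w$ is an automorphism, then
\begin{equation}\label{eq:lower}
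f\in\mc P_n\ \Longrightarrow\ f\circ w-f\in\mc P_{n-1},
\end{equation}
because the $n$-fold differences of $f$ are constant. We say that $Z$ is \emph{$p$-polynomial} if some $\mc P_n$ separates points. In that case every continuous function $Z\to\mb F_p$ has finite degree.

\begin{proposition}\label{prop:triang}
Let $Z$ be a $p$-polynomial minimal system, and let $W$ be a finite group of automorphisms. Then there is a closed nilpotent group of homeomorphisms of $Z$ that is transitive, contains the action, and commutes with $W$.
\end{proposition}
\begin{proof}
We first construct coordinates on $Z$. By minimality $W$ acts freely, and by \eqref{eq:lower} it is a $p$-group. Given two $W$-orbits, a product of boundedly many functions of bounded degree equals 1 at one of their points and 0 at all the others. Summing its translates over $W$, we see that for some $s$ the space $\mc P_s^W$ of $W$-invariant functions in $\mc P_s$ separates $W$-orbits.

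For $0\le j\le s$, let $Z_j$ be the image of $Z$ in $\Hom(\mc P_j^W,\mb F_p)$. Thus $Z_0$ is a point and $Z_s=Z/W$. Adding an element of the annihilator of $\mc P_{j-1}^W$ commutes with the action. By minimality, the elements of this annihilator that preserve $Z_j$ form a closed subgroup $U_j$, which acts simply transitively on the fibers of $Z_j\to Z_{j-1}$. Choose functions $x_{j,i}\in\mc P_j^W$, $i\in I_j$, whose restrictions to $U_j$ form a basis of its dual. They identify $Z_j$ with $Z_{j-1}\times\mb F_p^{I_j}$, and $U_j$ acts by translating the new coordinates.

Since $Z$ is totally disconnected, we may write $Z=(Z/W)\times W$, with $W$ acting on the right on the second factor. A central series of $W$ with quotients of order $p$ continues the tower up to $Z_t=Z$. At each of these levels $U_j=\mb F_p$, and we take the new coordinate to be a function of the $W$-component alone. At every level $U_j$ acts on $Z_j$ by automorphisms, and the degrees of all the coordinates are bounded by some $s'$.

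We claim that a function $f$ on $Z_j$ of degree at most $n$ is a polynomial in the coordinates, of total degree bounded in terms of $j,n,s'$. Write $f=f(\zeta,x)$ with $\zeta\in Z_{j-1}$ and $x\in\mb F_p^{I_j}$. By continuity $f$ depends on only finitely many coordinates. Let $\partial^\alpha$ denote the iterated differences in $x$. By \eqref{eq:lower}, $\partial^\alpha f$ has degree at most $n-|\alpha|$. Newton's formula, with all indices $\alpha_i,\beta_i<p$, gives
\[
f=\sum_{|\alpha|\le n}c_\alpha(\zeta)\binom{x}{\alpha},\qquad
c_\alpha(\zeta)=\partial^\alpha f(\zeta,0)=\sum_{|\beta|\le n}\binom{-x}{\beta}\,\partial^{\alpha+\beta}f(\zeta,x).
\]
The second identity shows that $c_\alpha$ has degree at most $n(s'+1)$. The claim follows by induction on $j$.

Call a homeomorphism $h$ \emph{$D$-triangular} if each $x_{j,i}\circ h-x_{j,i}$ is a polynomial of total degree at most $D$ in the coordinates of levels below $j$. For a suitable $D$, the following maps are all $D$-triangular.
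\begin{itemize}
\item The maps of the action. Each difference of $x_{j,i}$ along the action is $U_j$-invariant and has degree at most $s'$, so the claim applies.
\item The maps that add constants to the coordinates of levels at most $s$ and fix the $W$-component.
\item The left multiplications of the $W$-component by elements of $W$.
\end{itemize}
All these maps commute with $W$, and those of the last two kinds generate a transitive group.

Give the coordinates of level $j$ the weight $(D+1)^j$, and let $\mc W_n$ be the span of the monomials of weight at most $n$. Let $H_0$ be the group of homeomorphisms that preserve $\mc W_n$ and act trivially on $\mc W_n/\mc W_{n-1}$ for every $n\le(D+1)^t$. This group is closed and contains every $D$-triangular map. It acts faithfully on a space with a finite flag, trivially on the successive quotients, so it is nilpotent. The centralizer of $W$ in $H_0$ has the required properties.
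\end{proof}

\begin{lemma}\label{lem:sylow}
Let $Z$ be a minimal subshift of finite topological order over a countable abelian group $B$. Then $Z$ is a finite product of minimal systems $Z_p$, indexed by distinct primes, with $Z_p$ being $p$-polynomial. Every automorphism of $Z$ acts separately on these factors.
\end{lemma}
\begin{proof}
By (F3), $Z$ is a compact nilspace, of step $k$ say. It is totally disconnected, so its structure groups are profinite and its finite-rank factors are finite. By (F2), some fibration $\psi$ from $Z$ onto a finite nilspace $M$ determines the symbol at the origin. Fix $\zeta_0\in Z$. Then $Z$ is isomorphic to the orbit closure of the morphism $q:B\to M$, $q(b)=\psi(b\zeta_0)$.

Write $B$ as a quotient of $\mb Z^\omega$. By (F5) and compactness, $q=\theta\circ\wt q$, where $\wt q$ is a polynomial of degree at most $k$ from $\mb Z^\omega$ to a finite abelian group $C$, and $\theta:C\to M$ is a map. Let $\wt q_p$ be the component of $\wt q$ in the Sylow subgroup $C_p$, and let $\wt Z_p$ be its orbit closure.

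Let $E_p$ be the enveloping semigroup of the shift on the compact group of polynomials $\mb Z^\omega\to C_p$ of degree at most $k$. Each $\epsilon\in E_p$ is additive, and $\epsilon-1$ lowers degrees. By the binomial theorem, $\epsilon^{p^c}=1$ for some $c$ independent of $\epsilon$. So $E_p$ is a group, $\wt Z_p=E_p\wt q_p$ is minimal, and the shift acts on $\wt Z_p$ through $B_p:=\mb Z^\omega/p^c\mb Z^\omega$.

By the Chinese remainder theorem, the orbit closure of $\wt q$ is $\prod_p\wt Z_p$ with the product action of $\prod_pB_p$. It has $Z$ as a factor, so $E=\prod_pE_p$ acts transitively on $Z$. Each component of an element of $E$ is a power of that element. Hence the stabilizer of $q$ is the product of its intersections with the groups $E_p$. It follows that $Z\cong\prod_pZ_p$, where $Z_p=E_pq$ is a factor of $\wt Z_p$.

The points of $Z_p\subset M^B$ are separated by the indicator functions of the values of single coordinates. On $\wt Z_p$, each such function is obtained by composing one $C_p$-valued coordinate with a map $C_p\to\mb F_p$. All maps $C_p\to\mb F_p$ are polynomials of bounded degree, so these functions have bounded degree. Thus $Z_p$ is $p$-polynomial.

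Finally, let $w$ be an automorphism. The $p$-component of $w(\zeta)$ is invariant under $B_{p'}$ for every $p'\ne p$. By minimality it depends only on the $p$-component of $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
Let $\Gamma=\mb Z^d\oplus B$ with $mB=0$. By (F1), the given system is a minimal nilspace system of some step $k$. By (F2) it is an inverse limit of finite-rank nilspaces $M_n$, under $\mb Z^d$-consistent fibrations $\psi_n$. Thus $\mb Z^d$ acts on each $M_n$ by translations. The images of the maps $\xi\mapsto(\psi_n(b\xi))_{b\in B}$ form an increasing generating sequence of factors.

It suffices to show that each of these factors is translational. Fix one of them, and denote it by $X\subset M^B$, where $M=M_n$. Here $\mb Z^d$ acts coordinatewise and $B$ acts by shifts. The system $X$ is minimal and distal, it has topological order $k$, and each of its points is a morphism $\mc D_1(B)\to M$.

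Fix $\xi_0\in X$. We claim that $\xi_0$ takes only finitely many values. Each value $\xi_0(b)$ is taken by the morphism $j\mapsto\xi_0(jb)$ on $\mb Z/m\mb Z$. So it is enough to show that only finitely many morphisms $\mc D_1(\mb Z/m\mb Z)\to M$ have a given value at 0. We use induction on $k$. Two such morphisms with the same projection to the $(k-1)$-step factor differ by a polynomial of degree at most $k$ that vanishes at 0 and takes values in the last structure group. Such a polynomial is annihilated by $m^k$, as one sees by induction on the degree, summing its derivative over a period. A compact abelian Lie group has finite $m^k$-torsion, so the claim follows.

Let $N$ be the $\mb Z^d$-orbit closure of $\xi_0$, which is minimal by distality. The coordinate map $N\to M$, $\xi\mapsto\xi(b)$, is $\mb Z^d$-equivariant, so it is determined by $\xi_0(b)$. These maps therefore form a finite set $\mc F$, and finitely many coordinates $b_1,\dots,b_\ell$ separate the points of $N$. By (F3), $N$ is a nilspace, and these coordinates give an injective morphism $N\to M^\ell$. By (F2), $N$ has finite rank. By (F4) and minimality, the nilpotent Lie group $L$ generated by $\Theta(N)^0$ and $\mb Z^d$ is transitive on $N$.

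We identify $\mc F^B$ with a compact set of $\mb Z^d$-equivariant maps $N\to M^B$. Let $Z\subset\mc F^B$ be the closure of the set of restrictions $b|_N$, $b\in B$, and let $\iota\in Z$ be the inclusion of $N$. Evaluation at $\xi_0$ identifies $Z$ with the $B$-orbit closure of $\xi_0$. So $Z$ is a minimal subshift of topological order $k$. The evaluation map $Z\times N\to X$ is continuous and equivariant, hence surjective.

We now determine the fibers of this map. Every $\zeta\in Z$ is injective, because some shift of $\zeta$ agrees with $\iota$ in the coordinates $b_1,\dots,b_\ell$. Let $W=\{w\in Z:w(N)=N\}$. This set is finite, since $w$ is determined by those $\ell$ coordinates of $w(\xi_0)$. For $w\in W$ we have $b\circ w\in Z$ for all $b\in B$, and hence $\zeta\circ w\in Z$ for all $\zeta\in Z$. Thus $W$ is a finite group of automorphisms of $N$, and it also acts on $Z$ by automorphisms.

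Suppose that $\zeta(\xi)=\zeta'(\xi')$. Then the minimal sets $\zeta(N)$ and $\zeta'(N)$ coincide, so we can define $w=\zeta^{-1}\circ\zeta'$. Choose $\beta_i\in B$ with $\beta_i\zeta\to\iota$. Then $\beta_i\zeta'\to w$, so $w\in W$, and $(\zeta',\xi')=(\zeta\circ w,w^{-1}\xi)$. We have shown that
\[
X\cong(Z\times N)/W ,
\]
where $B$ acts on $Z$ and $\mb Z^d$ acts on $N$.

Next we check that $L$ commutes with $W$. Let $w\in W$, and consider the map on $N^{\{0,1\}^n}$ that applies $w$ on one face of codimension 1. It commutes with the coordinatewise action of the cubes of $\mb Z^d$. It also sends constant cubes to dynamical cubes, because $N$ is minimal. Hence it preserves the dynamical cubes, which means that $w\in\Theta(N)$. The adjoint action of $w$ is unipotent and of finite order, so it is trivial. Thus $w$ commutes with $\Theta(N)^0$, and therefore with $L$.

Apply Lemma \ref{lem:sylow} to $Z$, and then apply Proposition \ref{prop:triang} to each $Z_p$ with the group of automorphisms induced by $W$. Taking the product gives a nilpotent Polish group $H$ that acts transitively on $Z$, contains the action of $B$, and commutes with $W$.

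The group $G=H\times L$ now acts continuously and transitively on $X$, and its action contains that of $\Gamma$. By Effros's theorem, $X$ is homeomorphic to $G/\Lambda$, where $\Lambda$ is a point stabilizer. Being nilpotent, $G$ preserves some probability measure on $X$. By (F6) this is the given measure.
\end{proof}

\begin{remark}
The degrees of the translational systems produced in Theorem \ref{thm:pos} may exceed the order $k$. If the degree is required to be $k$, then Theorem \ref{thm:main} and \cite[Theorem 5.1]{CGS} settle the question of validity in all orders for every group except $\mb Z^d\oplus B$ with $B$ infinite of bounded exponent. We do not decide whether degree $k$ can always be attained for those groups.
\end{remark}

\end{document}
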